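\documentclass[letterpaper]{amsart}
\usepackage{amsfonts,amssymb,amsmath,enumerate,url}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{example}[theorem]{Example}

\begin{document}
\title[Fr\"oberg's conjecture in large degree]
{On the degrees of relations on generic forms: Fr\"oberg's conjecture in large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Fr\"oberg's conjecture for $r$ generic forms of degree $d$ in $n$ variables, over a field of any characteristic, whenever $d$ exceeds a bound that depends only on $n$ and $r$. The degrees may also differ from each other by a small fraction of $d$. This determines the smallest degree of a non-Koszul relation on such forms. As an application, we show that the quotient ring has the weak Lefschetz property.
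\end{abstract}
\maketitle

\section{Introduction}
This paper is about the following question.

\begin{question}\label{Q}
Let $k$ be a field, let $R=k[x_1,\ldots,x_n]$, and let $d_1,\ldots,d_r$ be positive integers with $r>n$. How large can the smallest degree of a non-Koszul relation on forms $f_1,\ldots,f_r\in R$ of degrees $d_1,\ldots,d_r$ be?
\end{question}

\begin{notation}
The degree of a homogeneous relation $\sum a_if_i=0$ is $\deg a_i+d_i$. We write $H_j(f)$ for the Koszul homology of $f=(f_1,\ldots,f_r)$, and $\mathcal E(f)$ for the smallest degree of a non-Koszul relation, that is, the initial degree of $H_1(f)$. Define integers $F(m)$ by
$$\sum_m F(m)T^m=\frac{(1-T^{d_1})\cdots(1-T^{d_r})}{(1-T)^n},$$
and let $m_0$ be the smallest $m\ge0$ with $F(m)\le0$.

Forms are called generic if their coefficients are algebraically independent over the prime field. We enlarge $k$ whenever this is convenient.
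\end{notation}

By semicontinuity, $\mathcal E(f)$ is largest for generic forms. Fr\"oberg predicted that these have no non-Koszul relation until a dimension count forces one. In terms of Hilbert functions:

\begin{conjecture}[\cite{Fr}]\label{conj}
Let $f_1,\ldots,f_r$ be generic and let $A=R/(f_1,\ldots,f_r)$. Then $\dim A_m=F(m)$ for $m<m_0$, and $A_{m_0}=0$.
\end{conjecture}

The conjecture was proved for $n=2$ in \cite{Fr} and for $n=3$ in \cite{An}. For $r=n+1$ and $\mathrm{char}(k)=0$ it follows from \cite{St} (see also \cite{W}, \cite{RRR}), because the forms $x_1^{d_1},\ldots,x_n^{d_n},(x_1+\cdots+x_n)^{d_{n+1}}$ already have the predicted Hilbert function. Results for low degrees $m$, or for a very large number of forms, are in \cite{HL}, \cite{Au} and \cite{Ne}, and further cases with $n=4$ are in \cite{MM}. We refer to \cite{FLOS} for a survey.

Powers of linear forms cannot settle the problem in general. For $r=n+2$ they may have relations of too small a degree even in characteristic zero (see \cite{FLOS}). In positive characteristic this happens already for $r=n+1$. Vraciu \cite{Vr} computed the smallest degree of these relations under certain assumptions on the $d_i$. The related classification of monomial complete intersections with the weak Lefschetz property was completed in \cite{KMRR} and \cite{La}; see \cite{LN} for its connection with Conjecture \ref{conj}.

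Our main result holds for every $n$, every $r$ and every characteristic.

\begin{theorem}\label{main}
For all $r>n\ge2$ there are constants $d_0$ and $\epsilon_0>0$, depending only on $n$ and $r$, with the following property. Let $k$ be any field, let $d\ge d_0$, and let $f_1,\ldots,f_r\in R$ be generic forms whose degrees satisfy $d\le d_i\le(1+\epsilon_0)d$. Then:

{\rm(I)} Conjecture \ref{conj} holds for $f_1,\ldots,f_r$.

{\rm(II)} $\mathcal E(f)$ is the smallest $m$ such that $F(m)<0$.
\end{theorem}

\begin{observation}
{\bf 1.} Over an infinite field, the conclusions hold on a nonempty Zariski open set of $r$-tuples. For arbitrary forms of these degrees, semicontinuity gives $\dim A_m\ge F(m)$ for every $m<m_0$, and {\rm(II)} becomes an upper bound. Thus {\rm(II)} answers Question \ref{Q} for these degrees.

{\bf 2.} We do not compute $d_0$. The theorem says nothing about small degrees, or about degrees that are far from each other.
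\end{observation}

\begin{example}
{\rm Consider six forms of degree $d$ in four variables, the first case beyond \cite{An} and \cite{St}. For large $d$ and $m<m_0$ we obtain}
$$\dim A_m=\dim R_m-6\dim R_{m-d}+15\dim R_{m-2d}.$$
{\rm Both $m_0/d$ and $\mathcal E(f)/d$ tend to the root $2.24\ldots$ of $t^3-6(t-1)^3+15(t-2)^3$.}
\end{example}

The proof is organized as follows. In Section 2 we differentiate relations with respect to the coefficients of a generic form. This shows that multiplication by a generic form is injective if the forms of its degree, taken together, enlarge every subspace. In Section 3 we use this in an induction on $n$ and $r$, which controls all Koszul homology modules outside of $o(d)$ degrees. The remaining degrees include $m_0$. To reach them, we show in Section 4 that making the forms vanish on a finite scheme creates enough room for Section 2 to apply in degree $m_0$ itself. In Section 5 we move the forms away from that scheme, and a symmetry argument shows that no rank is lost. The weak Lefschetz property is deduced in Section 6.

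Several ingredients have precedents. Relations are differentiated with respect to the variables in \cite{RRR} and \cite{Vr}. The vector fields in Lemma \ref{diff} are those used on universal hypersurfaces, as in \cite{Vo}, and the chain of subspaces there is modeled on Wong sequences \cite{IKQS}. Lemma \ref{window} is a version of the product theorem for the normalized matching property \cite{Ha}, \cite{HK}. Ideals generated by forms through general points are studied in \cite{GKT}, and the concavity argument of Section 5 is in the spirit of \cite{Ne}.

\section{Differentiating relations}

All modules are graded, with finite dimensional components. We write $M^\vee$ for the graded dual, so that $M^\vee_m=(M_{-m})^*$.

\begin{lemma}\label{diff}
Let $\kappa:M\to M'$ be a homogeneous map, of any degree, of modules over $k_0[x_1,\ldots,x_n]$, where $k_0$ is a field. Let $g=\sum_{|u|=e}c_ux^u$, where the $c_u$ are indeterminates, and extend scalars to $k=k_0(c_u:|u|=e)$. Suppose that $m\in\mathbb Z$, $w\in\mathbb N$ and $\gamma>0$ satisfy $(1+\gamma)^w>\dim M_m$, and that
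$$\dim R_e\kappa(U)\ge(1+\gamma)\dim U\quad\text{for every subspace }U\subseteq M_m .$$
If $M$ has no socle in degrees less than $m$, then $g\kappa$ is injective in all degrees $\le m-(n+1)w$.
\end{lemma}

\begin{proof}
Let $K=\ker(g\kappa)$. Let $T_u(t)=\sum_st^s\partial_u^{[s]}$ be the Taylor expansion of the substitution $c_u\mapsto c_u+t$. The Hasse derivatives $\partial_u^{[s]}$ act on $M$ and $M'$ through $k$. They commute with each other, with $\kappa$, and with the variables. Applying $T_u(t)$ to $g\kappa a=0$ gives
\begin{equation}\label{d1}
x^u\kappa\,\partial_u^{[s]}a=-g\kappa\,\partial_u^{[s+1]}a\qquad(a\in K).
\end{equation}
Let $K_i^s$ be the span of the elements $\partial_u^{[s]}a$ with $a\in K_i$ and $|u|=e$.

If $x_\alpha x^u=x_\beta x^v$, then $\Theta=T_u(tx_\alpha)T_v(-tx_\beta)$ commutes with $g$. Hence its coefficient of $t^l$ maps $K_i$ to $K_{i+l}$. From $T_u(tx_\alpha)=T_v(tx_\beta)\Theta$ we get
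\begin{equation}\label{d2}
x_\alpha^s\partial_u^{[s]}a-x_\beta^s\partial_v^{[s]}a\in\sum_{l=1}^sR_{s-l}K_{i+l}^{s-l}\qquad(a\in K_i).
\end{equation}
We claim that for $b\ge ns$,
\begin{equation}\label{d3}
R_{e+b}\,\kappa K_i^s\subseteq g\kappa\,R_bK_i^{s+1}+\sum_{l=1}^sR_{e+b-l}\,\kappa K_{i+l}^{s-l}.
\end{equation}
The left side is spanned by elements $x^{\mu-su}\kappa\,\partial_u^{[s]}a$, where $\mu\ge su$ componentwise and $|\mu|=(s+1)e+b$. Since $\sum_\alpha\lfloor\mu_\alpha/(s+1)\rfloor\ge(|\mu|-ns)/(s+1)\ge e$, there is an exponent $v$ with $|v|=e$ and $(s+1)v\le\mu$. We can pass from $u$ to $v$ by moving one unit at a time between coordinates, through exponents $u'$ with $su'\le\mu$. By (\ref{d2}), our element is congruent to $x^{\mu-sv}\kappa\,\partial_v^{[s]}a$ modulo the last sum in (\ref{d3}). As $x^v$ divides $x^{\mu-sv}$, the claim follows from (\ref{d1}).

Put $i=m-(n+1)w$. For $0\le j\le w$ define
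$$W_j=\sum_{l,s\ge0,\ l+s\le j}R_{(n+1)w-l}\,K_{i+l}^s\subseteq M_m .$$
In each term $(n+1)w-l\ge ns$. So (\ref{d3}) and induction on $s$ give $R_e\kappa W_j\subseteq g\kappa W_{j+1}$ for $j<w$. Therefore $\dim W_{j+1}\ge(1+\gamma)\dim W_j$, and this forces $W_0=R_{m-i}K_i=0$. The assumption on the socle now shows that $K$ vanishes in degree $i$ and in all lower degrees.
\end{proof}

We will also need three elementary facts.

\begin{lemma}\label{socle}
Suppose that $H_i(f)$ vanishes in degrees $\le m+n$ for all $i>j$, and that $m+n<(n+j)\min_l d_l$. Then $H_j(f)$ has no socle in degree $m$.
\end{lemma}
\begin{proof}
Use the spectral sequence $E^2_{a,b}=\mathrm{Tor}_a^R(k,H_b(f))\Rightarrow H_{a+b}(f;k)$ in internal degree $m+n$. The socle in question is $E^2_{n,j}$. It receives no differentials, and the targets of its differentials vanish. So it survives to the abutment, which is zero in this degree.
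\end{proof}

\begin{lemma}\label{band}
If a module $K$ has no socle in the degrees from $m$ to $m+(a+n)e$, then $(a+n)\dim K_{m+e}\ge a\dim K_m$.
\end{lemma}
\begin{proof}
Multiplication by $\sum_ix_i^eT^{i}$ sends polynomials in $T$ of degree $<a$ with coefficients in $K_m$ to polynomials of degree $<a+n$ with coefficients in $K_{m+e}$. By the Dedekind--Mertens lemma for modules \cite{No}, the coefficients of an element of the kernel are killed by $(x_1^e,\ldots,x_n^e)^a$. This ideal contains $R_{(a+n)e}$, so the map is injective.
\end{proof}

\begin{lemma}\label{urn}
If $K\subseteq R$ is a homogeneous ideal, then $\dim K_m/\dim R_m$ is nondecreasing for $m\ge0$.
\end{lemma}
\begin{proof}
We may assume that $K$ is a monomial ideal. Choose a monomial $x^u$ of degree $m$ uniformly, and multiply it by $x_i$ with probability $(u_i+1)/(m+n)$. The product is uniformly distributed in degree $m+1$, and it lies in $K$ if $x^u$ does.
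\end{proof}

\section{Koszul homology away from the critical degrees}

For $r\ge n\ge1$ let
$$\chi_{n,r}(t)=\frac1{(n-1)!}\sum_{0\le l\le t}(-1)^l\binom rl(t-l)^{n-1}.$$
The function $\chi_{r,r}$ is the $r$-fold convolution of the indicator function of $[0,1)$, and $\chi_{n-1,r}$ is the derivative of $\chi_{n,r}$. In particular $\chi_{n,r}$ is supported on $[0,r]$, and it is symmetric up to sign under $t\mapsto r-t$.

\begin{lemma}\label{spline}
There are numbers $z_j=z_j(n,r)$, with $0=z_0<z_1<\cdots<z_{r-n+1}=r$, such that $(-1)^j\chi_{n,r}$ is positive and log-concave on $(z_j,z_{j+1})$. We have $z_j+z_{r-n+1-j}=r$ and $z_{j+1}\le n+j$. If $n\ge2$, then
\begin{equation}\label{inter1}
z_j(n,r)<z_{j+1}(n-1,r)<z_{j+1}(n,r)\qquad(0\le j\le r-n),
\end{equation}
and for $0\le j<r-n$,
\begin{multline}\label{inter2}
z_j(n,r-1)<z_{j+1}(n,r)-1<z_{j+1}(n-1,r-1)\\ <z_{j+1}(n,r)<z_{j+1}(n,r-1).
\end{multline}
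\end{lemma}

\begin{proof}
On $(j,j+1)$ we have $\chi_{1,r}=(-1)^j\binom{r-1}j$, so $z_j(1,r)=j$. Each differentiation adds at least one sign change in $(0,r)$. There are none for $n=r$ and there are $r-1$ for $n=1$, so $\chi_{n,r}$ has exactly $r-n$. By induction on $n$, it is strictly monotone between consecutive points $z_j(n-1,r)$. It vanishes at $0$ and $r$, so it changes sign once inside each of these intervals except the first and the last. This defines the $z_j$ and proves (\ref{inter1}).

Put $\phi=|\chi_{n,r}|$. On $(z_j,z_{j+1}(n-1,r))$, the ratio
$$\frac{\phi(t)}{\phi'(t)}=\int_0^{t-z_j}\frac{\phi'(t-s)}{\phi'(t)}\,ds$$
increases, because $\phi'$ is log-concave there. The same argument works on the other side of the maximum. Hence $\phi$ is log-concave on $(z_j,z_{j+1})$.

For $n\ge2$ we prove (\ref{inter2}), together with $z_{j+1}-z_j>1$, by induction on $r$. The case $r=n$ is clear. Let $y_j=z_j(n,r-1)$. The function
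\begin{equation}\label{rec}
\chi_{n,r}(t)=\chi_{n,r-1}(t)-\chi_{n,r-1}(t-1)
\end{equation}
has opposite signs at $y_j+1$ and $y_{j+1}$. This accounts for all its sign changes, so $y_j+1<z_{j+1}<y_{j+1}$, and the bound on the gaps follows. Since $\chi_{n,r-1}$ has the same value at $z_{j+1}-1$ and $z_{j+1}$, its extremum lies between them. This gives (\ref{inter2}). Finally, $z_{j+1}\le n+j$ because all gaps are at least $1$.
\end{proof}

\begin{convention}
Fix $n$ and $r$. To prove Theorem \ref{main} it is enough to take an arbitrary sequence of data $(k,d,d_1,\ldots,d_r)$ with $d\to\infty$ and $d_i/d\to1$, and to prove the conclusion for all but finitely many terms. From now on we work with such a sequence. Modules and degrees vary with the term, and assertions are meant for large $d$.

We write $m\sim t$ if $m/d\to t$. A statement holds \emph{over} an interval $\Omega$ if, for each closed (possibly unbounded) interval $\Omega'\subseteq\Omega$, it holds in all degrees $m\in d\Omega'$ once $d$ is large.
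\end{convention}

Note that $F(m)=d^{n-1}(\chi_{n,r}(t)+o(1))$ when $m\sim t$ (with $t\notin\mathbb Z$ if $n=1$).

\begin{definition}
A module $M$ is \emph{balanced} over $\Omega$ if the following holds for each compact interval $\Omega'\subseteq\Omega$. Uniformly for $m\le m'$ in $d\Omega'$ and for graded submodules $K\subseteq M$,
$$\frac{\dim K_{m'}}{\dim M_{m'}}\ge(1-o(1))\frac{\dim K_m}{\dim M_m},\qquad
\frac{\dim(M/K)_{m'}}{\dim M_{m'}}\le(1+o(1))\frac{\dim(M/K)_m}{\dim M_m}.$$
\end{definition}

The errors are multiplicative. So the definition controls very small submodules and quotients as well, which is what Lemma \ref{diff} requires.

\begin{theorem}\label{coarse}
Let $r\ge n\ge1$, let $f_1,\ldots,f_r$ be generic, and let $0\le j\le r-n$. Then:

{\rm(a)} $H_j(f)$ vanishes over $(-\infty,z_j)$ and over $(z_{j+1},\infty)$.

{\rm(b)} $H_j(f)$ is balanced over $(z_j,z_{j+1})$.
\end{theorem}

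If $n=1$ and $d_1$ is the smallest degree, then $H_j(f)$ is a direct sum of copies of $k[x_1]/(x_1^{d_1})$ generated in degrees $\sim j$, and the theorem is clear. So we assume that $n\ge2$ and that the theorem holds in $n-1$ variables.

\begin{notation}
Let $\bar H_j$ be the Koszul homology of $r$ generic forms of degrees $d_i$ in $R/(x_n)$. Let $\bar z_j=z_j(n-1,r)$ and $\phi=|\chi_{n,r}|$. For a module $M$ of finite length put $M^\dagger=M^\vee(n-\sum_{i=1}^r d_i)$.
\end{notation}

Self-duality of the Koszul complex and local duality give $H_j(f)^\dagger\cong H_{r-n-j}(f)$. The following definition lists the properties of $H_j(f)$ that we will use. In Section 4 it will be applied to another module.

\begin{definition}\label{type}
A module $M$ of finite length has \emph{type} $j$ if:
\begin{enumerate}[\rm(i)]
\item $M$ vanishes over $(-\infty,z_j)$;
\item $x_n$ is injective on $M$ over $(-\infty,\bar z_{j+1})$;
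\item there is an embedding $M/x_nM\subseteq\bar H_j$ which is an equality over $(z_j,\infty)$;
\item $M$ has no socle over $(-\infty,z_{j+1})$.
\end{enumerate}
\end{definition}

Let $M$ have type $j$ and let $K\subseteq M$ be a submodule. Let $K^{[s]}$ be the image of $K:_Mx_n^s$ in $\bar H_j$. These submodules increase with $s$. For $b<m$ put
$$\mathsf k(b,m)=\sum_{b<i\le m}\dim K_i^{[m-i]},\qquad \mathsf h(b,m)=\sum_{b<i\le m}\dim(\bar H_j)_i,\qquad \mathsf l=\mathsf h-\mathsf k .$$
Suppose that $m\sim t<\bar z_{j+1}$. By (ii), for $i\le m$ there are exact sequences
$$0\to(K:x_n^{s+1})_{i-1}\to(K:x_n^s)_i\to K_i^{[s]}\to0 .$$
They give
\begin{equation}\label{sub}
\dim K_m=\dim(K:x_n^{m-b})_b+\mathsf k(b,m).
\end{equation}
If $b\sim\beta>z_j$, then by (iii) we also have
\begin{equation}\label{quot}
\dim(M/K)_m=\dim\big(M/(K:x_n^{m-b})\big)_b+\mathsf l(b,m).
\end{equation}
Theorem \ref{coarse}(a) in $n-1$ variables shows that
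\begin{equation}\label{hh}
\mathsf h(b,m)=d^{n-1}\big(|\chi_{n,r}(t)-\chi_{n,r}(\beta)|+o(1)\big)\quad\text{if }b\sim\beta\ge\bar z_j .
\end{equation}

\begin{lemma}\label{window}
Let $b\le b'$, $0<m-b\le m'-b'$ and $m'\sim t'<\bar z_{j+1}$. Assume either that $b\sim\beta>\bar z_j$, or that $j=0$ and $b\ge-1$. Then, uniformly in $K$,
$$\frac{\mathsf k(b',m')}{\mathsf h(b',m')}\ge(1-o(1))\frac{\mathsf k(b,m)}{\mathsf h(b,m)},\qquad
\frac{\mathsf l(b',m')}{\mathsf h(b',m')}\le(1+o(1))\frac{\mathsf l(b,m)}{\mathsf h(b,m)}.$$
\end{lemma}

\begin{proof}
The module $\bar H_j$ is balanced in the degrees $b<i\le m'$. For $j=0$ this uses Lemma \ref{urn} in the degrees $i\le d/2$. In the same range we have $\dim(\bar H_j)_i=(1+o(1))\omega(i)$ uniformly, where
$$\omega(i)=d^{n-2}\,\Big|\chi_{n-1,r}\Big(\frac{i+n}d\Big)\Big|\prod_{u=1}^{n-2}\frac{i+u}{i+n}.$$
(For $j=0$ and $i\le d/2$ the two are equal.) Each factor of $\omega$ is log-concave.

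Let $i$ and $i'$ be random integers in $(b,m]$ and $(b',m']$, with probabilities proportional to $\omega$. Then $i'$ stochastically dominates $i$. Also $m'-i'$ stochastically dominates $m-i$, because $\omega(m'-s)/\omega(m-s)$ is nondecreasing in $s$ and $m-b\le m'-b'$. If we couple $i$ and $i'$ by their quantiles, then both $i\le i'$ and $m-i\le m'-i'$ hold almost surely. In particular $K^{[m-i]}\subseteq K^{[m'-i']}$. Now apply the definition of a balanced module to $K^{[m-i]}$ in degrees $i\le i'$, and take expectations.
\end{proof}

\begin{prop}\label{lift}
Suppose that $M$ has type $j$ and $M^\dagger$ has type $r-n-j$. Then $M$ is balanced over $(z_j,z_{j+1})$, and $\dim M_m=d^{n-1}(\phi(t)+o(1))$ for $m\sim t$ in this interval.
\end{prop}

\begin{proof}
The formula for $\dim M_m$ follows from (i)--(iii) and (\ref{hh}) when $t<\bar z_{j+1}$, and by duality when $t>\bar z_{j+1}$. It holds at $\bar z_{j+1}$ too, since by (iii) the kernel and the cokernel of $x_n$ have dimension $O(d^{n-2})$ in each degree.

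We first show that $M$ is balanced over $(z_j,\bar z_{j+1})$. Passing to subsequences, we may assume that $m\sim t$ and $m'\sim t'$ in this interval. Let $\eta>0$ be small.

For the inequality on $K$, take $b=b'\sim z_j-\eta$ if $j>0$, and $b=b'=-1$ if $j=0$. Then $M_b=0$, so (\ref{sub}) and Lemma \ref{window} give
$$\dim K_{m'}\ge(1-o(1))\frac{\mathsf h(b,m')}{\mathsf h(b,m)}\dim K_m .$$
For the inequality on $M/K$, take $b=b'\sim z_j+\eta$. The first term on the right side of (\ref{quot}) does not increase with $m$, and $\mathsf h(b,m')\ge\mathsf h(b,m)$. Hence
$$\dim(M/K)_{m'}\le(1+o(1))\frac{\mathsf h(b,m')}{\mathsf h(b,m)}\dim(M/K)_m .$$
By (\ref{hh}), both ratios are as close as we wish to $\phi(t')/\phi(t)$ when $\eta$ is small.

Applying this to $M^\dagger$ shows that $M$ is balanced over $(\bar z_{j+1},z_{j+1})$. It remains to cross $\bar z_{j+1}$. Suppose that $m/d$ and $m'/d$ are within $\eta$ of this point. By (iv), for small $\eta$ we can apply Lemma \ref{band} with $a=\lfloor\eta^{-1/2}\rfloor$ and $e=m'-m$, both to $K$ and to $(M/K)^\dagger\subseteq M^\dagger$. This gives the two required inequalities up to factors that tend to $1$ as $\eta\to0$. We multiply the inequalities for the three ranges and let $\eta\to0$.
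\end{proof}

\begin{proof}[Proof of Theorem \ref{coarse}]
Write $H_j=H_j(f)$. We first show that (a) implies that every $H_j$ has type $j$. Then (b) follows from Proposition \ref{lift}. Conditions (ii) and (iii) come from the exact sequence
\begin{equation}\label{les}
H_{j+1}\to\bar H_{j+1}\to H_j(-1)\xrightarrow{x_n}H_j\to\bar H_j\to H_{j-1}(-1).
\end{equation}
Condition (iv) follows from Lemma \ref{socle}, because $z_{j+1}\le n+j$.

We prove (a) by induction on $r$. For $r=n$ the forms are a regular sequence, and (a) is clear. Let $r>n$, and put $M_j=H_j(f_1,\ldots,f_{r-1})$ and $y_j=z_j(n,r-1)$. Let $0\le j<r-n$, and let $t$ be slightly smaller than $z_{j+1}-1$. By (\ref{inter2}) and (\ref{rec}), both $t$ and $t+1$ lie in $(y_j,y_{j+1})$, and $|\chi_{n,r-1}(t+1)|>|\chi_{n,r-1}(t)|$. Since $M_j$ is balanced, there is a constant $\gamma>0$ such that
$$\dim R_{d_r}U\ge(1+\gamma)\dim U\quad\text{for all }U\subseteq(M_j)_m,\ m\sim t .$$
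Moreover $M_j$ has no socle over $(-\infty,y_{j+1})$. Lemma \ref{diff}, with $\kappa=1$ and $w=\lfloor\sqrt d\rfloor$, now shows that $f_r$ is injective on $M_j$ over $(-\infty,z_{j+1}-1)$.

Consider the exact sequence $M_j\to H_j\to(0:_{M_{j-1}}f_r)(-d_r)$. As $z_j\le y_j$, it shows that $H_j$ vanishes over $(-\infty,z_j)$ for $0\le j\le r-n$. The other half of (a) follows by duality.
\end{proof}

\section{Forms with a base scheme}

\begin{notation}
Let $r>n\ge2$. Put $\tau=z_1(n,r)$, $y=z_1(n,r-1)$ and $\bar y=z_1(n-1,r-1)$. By (\ref{inter2}),
$$0<\tau-1<\bar y<\tau<y .$$
Let $q=\lfloor d/\log d\rfloor$, $E=nq$ and $\nu=q^{n-1}$, and put
$$\mathfrak p=(x_1,\ldots,x_{n-1}),\quad J=(x_1^q,\ldots,x_{n-1}^q),\quad \ell_0=x_1+\cdots+x_{n-1},\quad\kappa=\ell_0^E .$$
Thus $\kappa\in\mathfrak p^E\subseteq J$, and $\dim(R/J)_m=\nu$ for $m\ge E$.

In this section $f_1,\ldots,f_{r-1}$ are generic elements of $J$, of degrees $d_1,\ldots,d_{r-1}$. We put
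$$B=\frac R{(f_1,\ldots,f_{r-1})},\qquad M=JB,\qquad M'=\frac J{(f_1,\ldots,f_{r-2})+f_{r-1}J}.$$
Multiplication by $\kappa$ defines maps $B\to M$ and $M\to M'$.
\end{notation}

\begin{lemma}\label{base}
{\rm(a)} For $j>0$, $H_j(f_1,\ldots,f_{r-1})$ vanishes over $(-\infty,y)$.

{\rm(b)} $\kappa$ is injective on $B$ over $(-\infty,\bar y)$.

{\rm(c)} $M$ vanishes over $(y,\infty)$.

{\rm(d)} $\kappa:M\to M'$ is surjective over $(\bar y,\infty)$.
\end{lemma}

\begin{proof}
We treat two cases together. Let $\lambda$ be either the empty list or the list $(\ell_0)$, and accordingly let $n'=n$ or $n'=n-1$. Put $\zeta=z_1(n',r-1)$, so that $\zeta=y$ or $\zeta=\bar y$. Let
$$\mathfrak c=(f_1,\ldots,f_{r-1})\quad\text{or}\quad\mathfrak c=(f_1,\ldots,f_{r-2})+f_{r-1}J+\kappa J,$$
respectively. It suffices to prove that $H_j(\lambda,f_1,\ldots,f_{r-1})$ vanishes over $(-\infty,\zeta)$ for $j>0$, and that $\mathfrak c=J$ over $(\zeta,\infty)$.

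These conditions are open, so we may specialize. Choose linear forms $\ell_1,\ldots,\ell_{r-1}$ in $\mathfrak p$, with $\ell_i=x_i$ for $i<n$, such that any $n-1$ of $\ell_0,\ldots,\ell_{r-1}$ are independent. Take $f_i=\ell_i^qg_i$ for $i<n$ and $f_i=\ell_i^Eg_i$ for $i\ge n$, where the $g_i$ are generic. Then $\deg g_i\sim1$. For $T\subseteq\{1,\ldots,r-1\}$, let $G_T$ be the list made of $\lambda$, the $\ell_i$ with $i\in T$, and the $g_i$ with $i\notin T$. If $|T|<n'$, the Koszul homology of $G_T$ is that of $r-1-|T|$ generic forms in $n'-|T|$ variables. In this case Lemma \ref{spline} gives
\begin{equation}\label{zeta}
\zeta-|T|\le z_1(n'-|T|,r-1-|T|)\le\zeta .
\end{equation}

For a list $G$ and forms $u,v$, there are exact sequences
\begin{equation}\label{prod}
H_j(G,u)(-\deg v)\to H_j(G,uv)\to H_j(G,v).
\end{equation}
Apply them first with $v=g_i$ for each $i$, and then to split the powers of the $\ell_i$. We find that the Hilbert function of $H_j(\lambda,f_1,\ldots,f_{r-1})$ is bounded by a sum of Hilbert functions of modules $H_j(G_T)(-s)$ with $s\ge\sum_{i\in T}\deg g_i$. For $j>0$ these modules vanish over $(-\infty,\zeta)$. This follows from Theorem \ref{coarse} and (\ref{zeta}) if $|T|<n'$, and from $\zeta\le n'$ otherwise.

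Next let $\mathfrak b$ be generated by the $(2E)$th powers of $\lambda,\ell_1,\ldots,\ell_{r-1}$. Let $\mathfrak a\subseteq\mathfrak b$ be obtained by replacing $\ell_i^{2E}$ with $\ell_i^{2E}g_i$ for each $i\ge1$. Note that $\mathfrak a\subseteq\mathfrak c$. Apply (\ref{prod}) with $j=0$ and $v=\ell_i^{2E}$, and then split the powers in all terms except $R/\mathfrak b$. This bounds the Hilbert function of $\mathfrak b/\mathfrak a$ by a sum of Hilbert functions of modules $H_0(G_T)(-s)$ with $|T|<r-1$ and $s=o(d)$. These modules vanish over $(\zeta,\infty)$. For $|T|<n'$ we again use Theorem \ref{coarse} and (\ref{zeta}). Otherwise $H_0(G_T)=k[x_n]/(x_n^a)$ with $a\sim1\le\zeta$.

Hence $\mathfrak c\supseteq\mathfrak b\supseteq\mathfrak p^{2nE}$ over $(\zeta,\infty)$. For $i<n$ the ideal $\mathfrak c$ also contains $x_i^qg_i$. Since $g_i\notin\mathfrak p$, multiplication by $g_i$ is bijective on $R/\mathfrak p^{2nE}$ in degrees $\ge2nE$. Therefore $\mathfrak c=J$ over $(\zeta,\infty)$.
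\end{proof}

By (a) and Lemma \ref{socle}, $B$ has no socle over $(-\infty,y)$.

We now apply Section 3 with $r-1$ in place of $r$; in particular $\phi=|\chi_{n,r-1}|$. The $f_i$ are generic modulo $x_n$, so (\ref{les}) is available. Since $x_n$ is regular on $R/J$, the module $M/x_nM$ embeds in $\bar H_0$, with equality in degrees $\ge E$. For the same reason $0:_Mx_n=0:_Bx_n$. This module is a quotient of $\bar H_1(1)$, with equality over $(-\infty,y)$ by (a). Dually, $M^\dagger/x_nM^\dagger$ embeds in $\bar H_{r-1-n}$, with equality over $(r-1-y,\infty)$. Finally, $M$ is generated in degree $q$. Together with (c), these facts show that $M$ has type $0$ and $M^\dagger$ has type $r-1-n$. By Proposition \ref{lift}, $M$ is balanced over $(0,y)$.

We have $\phi(\tau-1)=\phi(\tau)$, so being balanced gives no expansion between these two points. The next lemma provides it.

\begin{lemma}\label{strict}
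There is a constant $\delta>0$ such that, for $m\sim\tau-1$, $m'\sim\tau$ and every submodule $K\subseteq M$:

{\rm(a)} if $\dim K_m\le\frac34\dim M_m$, then $\dim K_{m'}\ge(1+\delta)\dim K_m$;

{\rm(b)} if $\dim K_m\ge\frac14\dim M_m$, then $\dim(M/K)_m\ge(1+\delta)\dim(M/K)_{m'}$.
\end{lemma}

\begin{proof}
We have $\dim M_{m'}=(1+o(1))\dim M_m$. So under the hypothesis of (a), the conclusion of (b) implies the conclusion of (a) with a smaller constant. The same is true with (a) and (b) exchanged. It is therefore enough to show that every $K$ satisfies one of the two conclusions.

Put $t=\tau-1$. Fix $t<t_1<t_2<\bar y$, and let $\rho=\phi(t_2)/\phi(t_1)>1$. Choose $\theta>1$ with $\theta^{n-2}<\rho<\theta^{n-1}$. Then choose $\beta>0$ with $\theta\beta<\min\{1,t_1-t,t_2-t_1\}$. Finally choose $0<\alpha<\min\{\beta,t\}$ so small that
$$\rho_1:=\Big(\frac{\theta\beta-\alpha}{\beta-\alpha}\Big)^{n-2}<\rho .$$
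Take integers $a\sim\alpha$, $b\sim\beta$, $b'\sim\theta\beta$, $m_1\sim t_1$ and $m_2\sim t_2$.

{\bf Case 1:} $(K:x_n^{m-a})_a=0$. By (\ref{sub}), (\ref{hh}) and Lemma \ref{window},
$$\dim K_{m_1}\ge(1-o(1))\frac{\phi(t_1)-\phi(\alpha)}{\phi(t)-\phi(\alpha)}\dim K_m .$$
The fraction is strictly larger than $\phi(t_1)/\phi(t)$. Since $M$ is balanced between $m_1$ and $m'$, the conclusion of (a) follows.

{\bf Case 2:} There is a nonzero form $u\in M_a=J_a$ with $x_n^{m-a}u\in K$. Let $L=M/(K:x_n^{m_1-b})$. As $m_1-b\ge m-a$, this is an $R/(u)$-module, and it is generated in degree $q$. The ring $R/(u)$ is generated in degrees $<a$ as a module over a polynomial ring in $n-1$ linear forms. Over that polynomial ring, $L$ has a filtration by cyclic modules generated in degrees $\le a+q$. Applying Lemma \ref{urn} to each of them, we get
$$\dim L_{b'}\le\Big(\frac{b'-a-q}{b-a-q}\Big)^{n-2}\dim L_b=(\rho_1+o(1))\dim L_b .$$
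Lemma \ref{window} gives $\mathsf l(b',m_2)\le(\rho_2+o(1))\,\mathsf l(b,m_1)$, where
$$\rho_2=\frac{\phi(t_2)-\phi(\theta\beta)}{\phi(t_1)-\phi(\beta)}.$$
We have $\rho_2<\rho$, because $\phi(\theta\beta)=\theta^{n-1}\phi(\beta)>\rho\,\phi(\beta)$. Since $m_2-b'\ge m_1-b$, equation (\ref{quot}) yields
$$\dim(M/K)_{m_2}\le\dim L_{b'}+\mathsf l(b',m_2)\le(\max\{\rho_1,\rho_2\}+o(1))\dim(M/K)_{m_1}.$$
Since $M$ is balanced between $m$ and $m_1$, and between $m_2$ and $m'$, the conclusion of (b) follows.
\end{proof}

The numbers $F(m)$ and $m_0$ still refer to all $r$ degrees. We have $m_0\sim\tau$, and $F(m)-F(m-1)=O(d^{n-2})$.

\begin{prop}\label{critical}
Let $g$ be a generic form of degree $e=d_r-E$, and put $f_r=\kappa g\in J$. Let $m\in\{m_0-1,m_0\}$. Then:
\begin{enumerate}[\rm(i)]
\item $H_j(f_1,\ldots,f_r)_m=0$ for $j\ge2$;
\item $(f_1,\ldots,f_r)_m=J_m$;
\item every relation $\sum a_if_i=0$ of degree $m$ with all $a_i\in J$ is a Koszul relation.
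\end{enumerate}
\end{prop}

\begin{proof}
Part (i) follows from Lemma \ref{base}(a). Put $w=\lfloor\sqrt d\rfloor$. For the moment let $m$ be any degree with $|m-m_0|\le(n+1)w+1$, and let $\mu=m-d_r$. Then $|F(m)|=O(d^{n-3/2})$, so $|F(m)|\le\nu/2$. By Lemma \ref{base}(a), $F(m)=\dim B_m-\dim B_\mu$, and the kernel of $M'_m\to M_m$ is isomorphic to $(R/J)_{m-d_{r-1}}$. Therefore
\begin{equation}\label{room}
\begin{split}
\dim B_\mu-\dim M_m&=\nu-F(m)\ge\nu/2,\\
\dim M'_m-\dim M_\mu&=\nu+F(m)\ge\nu/2 .
\end{split}
\end{equation}
Let $\gamma=\nu/(2\dim R_m)$. It has the order of $(\log d)^{1-n}$, so $\gamma<\delta$ and $(1+\gamma)^w>\dim R_m$.

Let $U\subseteq B_\mu$ be a subspace. Call $U$ \emph{small} if $\dim U\le\frac12\dim B_\mu$, and \emph{large} otherwise. If $U$ is small, apply Lemma \ref{strict}(a) to the submodule generated by $\kappa U$. By Lemma \ref{base}(b), we get
\begin{equation}\label{small}
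\dim R_e\kappa U\ge(1+\delta)\dim U\quad\text{in }M_m .
\end{equation}
If $U$ is large, apply Lemma \ref{strict}(b) to the submodule generated by $U\cap M$, in degrees $\mu$ and $m-E$. This is allowed because $\nu=o(d^{n-1})$. By Lemma \ref{base}(d), we get
\begin{equation}\label{large}
(1+\delta)\dim\big(M'_m/R_e\kappa(U\cap M)\big)\le\dim\big(M_\mu/(U\cap M)\big).
\end{equation}

We claim that $\kappa:M\to M'$ satisfies the expansion hypothesis of Lemma \ref{diff} in degree $\mu$. For small $U\subseteq M_\mu$ this follows from (\ref{small}). For large $U\subseteq M_\mu$, (\ref{large}) and (\ref{room}) give $\dim R_e\kappa U\ge\dim U+\nu/2$ in $M'_m$, which is enough.

We claim next that the dual $\kappa^\vee:M^\vee\to B^\vee$ of $\kappa:B\to M$ satisfies it in degree $-m$. Let $\Phi\subseteq(M_m)^*$, and let $U\subseteq B_\mu$ be the annihilator of $R_e\kappa^\vee\Phi$. Then $\Phi$ vanishes on $R_e\kappa U$, and we must show that $\dim B_\mu-\dim U\ge(1+\gamma)\dim\Phi$. If $U$ is small, then (\ref{small}) and (\ref{room}) give
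$$\dim\Phi\le\dim M_m-\dim U\le\dim B_\mu-\dim U-\nu/2 .$$
If $U$ is large, then (\ref{large}) gives $(1+\delta)\dim\Phi\le\dim B_\mu-\dim U$. This proves the claim.

The socle hypotheses of Lemma \ref{diff} hold, since $M$ has no socle over $(-\infty,y)$ and is generated in degree $q$. We conclude that for $m\in\{m_0-1,m_0\}$, the map $f_r:B_\mu\to M_m$ is surjective and the map $f_r:M_\mu\to M'_m$ is injective. The first statement is (ii). For a relation as in (iii), the second statement gives $a_r\in(f_1,\ldots,f_{r-1})$. After subtracting Koszul relations we may assume that $a_r=0$, and then the relation is Koszul by Lemma \ref{base}(a).
\end{proof}

\section{Proof of the main theorem}

\begin{prop}\label{remove}
Let $A$ be the quotient of $R$ by generic forms of degrees $d_1,\ldots,d_r$, and let $m\in\{m_0-1,m_0\}$. Then $\dim A_m\le\max\{F(m),0\}$.
\end{prop}

\begin{proof}
Assume that $k$ is algebraically closed. Let $X$ be the variety of tuples $(P_1,\ldots,P_\nu,f_1,\ldots,f_r)$ of the following kind. The set $Z=\{P_1,\ldots,P_\nu\}\subseteq\mathbb P^{n-1}$ consists of $\nu$ points that impose independent conditions on forms of degree $E$, and $f_i$ is a form of degree $d_i$ in the ideal $I_Z$. Then $X$ is a vector bundle over an open subset of $(\mathbb P^{n-1})^\nu$. So it is irreducible, and the symmetric group acts on it by permuting the points.

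Consider conditions (i)--(iii) of Proposition \ref{critical}, with $I_Z$ in place of $J$. Each one asserts the exactness of a complex of vector spaces at some positions. So each is open in any family of ideals with constant Hilbert function in degrees $\ge E$. Choose distinct $\theta_1,\ldots,\theta_q\in k$, and deform the generators $x_i^q$ of $J$ to $\prod_l(x_i-s\theta_lx_n)$. These complete intersections have constant Hilbert function, and for $s\ne0$ they define $\nu$ distinct points. The forms of Proposition \ref{critical} deform along with the generators. Hence (i)--(iii) hold at a general point of $X$. Fix such a point.

Let $H=H_1(f)_m$. By (i) and (ii), $\dim H=\nu-F(m)$. Choose homogeneous coordinates for each $P\in Z$. The coefficients of a Koszul relation vanish at $P$, so the maps $(a_1,\ldots,a_r)\mapsto a_i(P)$ are linear functionals on $H$. Let $\Lambda_P\subseteq H^*$ be their span. By (iii), $\sum_P\Lambda_P=H^*$.

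For $T\subseteq Z$ consider $\dim\sum_{P\in T}\Lambda_P$. Our point is general and $X$ is irreducible, so by symmetry this number depends only on $|T|$. Call it $\sigma(|T|)$. The dimension of a sum of subspaces is submodular, so $\sigma$ is concave. By the defect form of Rado's theorem (see \cite[Section 11.2]{Ox}), there are elements $\lambda_P\in\Lambda_P$ whose span has dimension
$$\min_{T\subseteq Z}\big(\nu-|T|+\sigma(|T|)\big).$$
By concavity, the minimum is attained at $T=\emptyset$ or at $T=Z$. So it equals $\min\{\nu,\dim H\}$.

Since $d_i\ge E$, there are forms $h_i$ of degree $d_i$ such that $\lambda_P(a)=\sum_ia_i(P)h_i(P)$ for every $P$. Let
$$\psi_f,\psi_h:\bigoplus_iR_{m-d_i}\to R_m$$
be the maps given by the $f_i$ and by the $h_i$. By (ii), evaluation on $Z$ identifies the cokernel of $\psi_f$ with $k^\nu$. The map $\ker\psi_f\to\mathrm{coker}\,\psi_f$ induced by $\psi_h$ has components $\lambda_P$, so its rank is $\min\{\nu,\dim H\}$. For general $s\in k$, the rank of $\psi_f+s\psi_h$ exceeds the rank of $\psi_f$ by at least this number. Therefore
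$$\dim A_m\le\nu-\min\{\nu,\nu-F(m)\}=\max\{F(m),0\}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $f_1,\ldots,f_r$ be generic and put $C=R/(f_1,\ldots,f_{r-1})$. By Theorem \ref{coarse} and Lemma \ref{socle}, over $(-\infty,y)$ the higher Koszul homology of $f_1,\ldots,f_{r-1}$ vanishes and $C$ has no socle. So in this range
\begin{equation}\label{final}
H_1(f)_m=(0:_Cf_r)_{m-d_r},\qquad\dim A_m=F(m)+\dim H_1(f)_m .
\end{equation}
Proposition \ref{remove} gives $A_{m_0}=0$ and $H_1(f)_{m_0-1}=0$. The submodule $0:_Cf_r$ has no socle in this range, so $H_1(f)_m=0$ for all $m<m_0$. This proves (I).

For $m\ge m_0$ in this range, (\ref{final}) says that $\dim H_1(f)_m=-F(m)$. The first negative value of $F$ occurs in a degree $\sim\tau<y$. This proves (II).
\end{proof}

\section{The weak Lefschetz property}

A graded Artinian algebra $A$ has the weak Lefschetz property if multiplication by some linear form is injective or surjective in each degree. For a fixed positive characteristic, monomial complete intersections of large degree often fail to have it (\cite{Vr}, \cite{KMRR}, \cite{La}). For generic forms in at most four variables it was established in characteristic zero in \cite{MM}. We obtain the following.

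\begin{corollary}
For all $r>n\ge2$ there are $d_0$ and $\epsilon_0>0$ with the following property. Over any field, if $d\ge d_0$ and $f_1,\ldots,f_r$ are generic forms with $d\le d_i\le(1+\epsilon_0)d$, then $A=R/(f_1,\ldots,f_r)$ has the weak Lefschetz property.
\end{corollary}

\begin{proof}
The ring $A/x_nA$ is defined by generic forms in $n-1$ variables. We apply Theorem \ref{main} to both $A$ and $A/x_nA$; the case of one variable is trivial. Let $m_1\le m_0$ be the smallest $m\ge0$ with $F(m)\le F(m-1)$. For $m<m_1$,
$$\dim(A/x_nA)_m=F(m)-F(m-1)=\dim A_m-\dim A_{m-1},$$
so $x_n:A_{m-1}\to A_m$ is injective. For $m\ge m_1$ we have $(A/x_nA)_m=0$, so it is surjective.
\end{proof}

\end{document}
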